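\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pn}{\mathcal P_n}
\newcommand{\UNO}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\wick}[1]{{:}#1{:}}

\begin{document}

\title{From the voter model to Wick powers and Hermite processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bramson and Griffeath (1979) showed that the density field of the voter
model in equilibrium has a Gaussian scaling limit. We find the scaling limit
of an arbitrary local observable, for short range and long range voter
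models. There are three regimes, determined by the first nonzero derivative
of the mean of the observable with respect to the density, and in one of
them the limit is a Wick power of the Gaussian field. In particular, in
dimension three and at density $1/2$ the area of the interface between the
opinions has non Gaussian fluctuations, and in dimension one all Hermite
processes appear as limits.

\medskip\noindent
{\bf Keywords:} voter model, non-central limit theorem, Wick power,
Rosenblatt process, long range dependence.

\noindent
{\bf MSC:} Primary 60K35; Secondary 60F05, 60G18.
\end{abstract}

\section{Introduction}

In the voter model, studied by Holley and Liggett \cite{HL}, each site of
$\Z^d$ holds an opinion $0$ or $1$, and at rate one it copies the opinion of
a randomly chosen site. See \cite{L} for the general theory. If the
underlying random walk is transient, there is an ergodic equilibrium
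$\nu_\rho$ for each density $\rho$, and its correlations are not summable.
Bramson and Griffeath \cite{BG} proved that for $d=3$ the number of ones in a
cube of side $N$ fluctuates on the scale $N^{5/2}$, and that the rescaled
density converges to the massless free field. Extensions are found in
\cite{M,HSt,PS,Z}. Drogin \cite{Dr}, following Hammond and Sheffield
\cite{HSh}, obtained fractional Brownian motion from a long range voter model
on $\Z$. These fluctuation results concern the linear observable $\eta(0)$,
and the limits are Gaussian.

Sums of nonlinear functions of a strongly dependent Gaussian field are
described by the theorems of Taqqu \cite{T1,T2}, Dobrushin and Major
\cite{DM}, and Breuer and Major \cite{BM}. There are counterparts for moving
averages \cite{Su,AT,HH}, and more recent non Gaussian limit theorems for
cluster counts of the free field \cite{MM} and for the square of a gradient
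interface \cite{DR}. The proofs use Gaussianity, a linear representation, or
a convex Hamiltonian, and none of these is at hand for $\nu_\rho$. The
central limit theorems for local functions of particle systems in
\cite{DLLY,P} hold at finite times and do not reach the equilibrium. As far
as we know, the problem of finding the limits of nonlinear observables of
the voter model has remained open, even for the number of pairs of
neighbors who disagree. The purpose of this paper is to solve it for all
local observables.

Our starting point is an idea of Bojdecki, Gorostiza and Talarczyk
\cite{BGT}. They took independent stable particles with charges $\pm1$ and
summed the products of the charges over pairs of particles in contact. They
showed that this sum behaves as the Wick square of the Gaussian
$\mathcal S'$-random variable which describes the total charge, and in this
way they obtained the Rosenblatt process (see \cite{Tr} for higher orders).
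Their proof replaces the sum by a polynomial in a mollified charge field,
passes to the Gaussian limit, and then removes the mollifier by a uniform
$L^2$ estimate. The voter model is also a system of charges,
$\sigma_x=2\eta(x)-1$, carried by the ancestral random walks, and the
disagreement of two neighbors is the contact term $(1-\sigma_x\sigma_y)/2$.
We follow the same three steps. However, the walks now coalesce, and the
moment formulas for Poisson systems are lost. We use the dynamics itself as
the mollifier, by conditioning on the remote past.

We now describe the results. Assume that the random walk is in the normal
domain of attraction of an isotropic $\alpha$-stable law, $\alpha<d$. For a
local function $f$, let $k$ be the order of the first nonzero derivative of
$u\mapsto\nu_u(f)$ at $u=\rho$. Consider the centered sum of the translates
of $f$ over a region of diameter $N$ (Theorem \ref{t:main}).
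\begin{itemize}
\item If $k(d-\alpha)<d$, the sum is of order $N^{d-k(d-\alpha)/2}$, and the
limit is a multiple of the $k$-th Wick power of the limit $X$ of the density
field.
\item If $k(d-\alpha)=d$, the sum is of order $(N^d\log N)^{1/2}$, and the
limit is a white noise with an explicit variance.
\item If $k(d-\alpha)>d$, the norming is $N^{d/2}$, and the limit is a white
noise, to which a derivative of $X$ may be added when $\alpha=2$. The white
noise vanishes only if $f$ is a constant plus a sum of discrete gradients.
\end{itemize}
For the nearest neighbor model on $\Z^3$ at density $1/2$, it follows that
the area of the interface in a cube has fluctuations of order $N^2$, with a
limit law of Rosenblatt type (Corollary \ref{c:area}). Long range models on
$\Z$ yield the Hermite processes of all orders and all parameters (Corollary
\ref{c:herm}).

The main step is Proposition \ref{p:red}. It says that the conditional
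expectation of $f$ given the remote past is close to an Appell polynomial in
the local density. Several ingredients come from other settings. Appell
polynomials were used for moving averages in \cite{Su,AT}, and conditioning
on the past in \cite{HH}. Expanding an observable in derivatives of its mean
is the idea of the second order Boltzmann--Gibbs principle \cite{GJ}. We
commute derivatives with the generator in the manner of Helffer and
Sj\"ostrand \cite{HSj}, and the martingale treatment of fluctuation fields
goes back to Holley and Stroock \cite{HSt}.

Section 2 collects facts on the voter model, Wick powers and martingales.
The reduction to polynomials and the main theorem are stated in Section 3,
and the two applications in Section 4. Some remarks are made in Section 5.
All proofs are in Section 6.

\medskip\noindent
Notation:\\
$\mathcal S,\mathcal S'$: the Schwartz space on $\R^d$ and its dual,\\
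$\mathcal T$: the linear span of $\mathcal S$ and the indicators of bounded
rectangles,\\
$e_1,\dots,e_d$: the unit vectors; $\tau_xg(\eta)=g(\eta(x+\cdot))$,\\
$\|\cdot\|_r$: the norm of $L^r(\nu_\rho)$; $|\cdot|_r$: the norm of
$\ell^r$,\\
$\Rightarrow$: convergence in law,\\
$C$: a constant which may change from line to line,\\
$O(t^{-c})$: a quantity bounded by $C(1+t)^{-c}$ for $t\ge0$.

\section{Background}

\subsection{The voter model}

Let $q$ be a symmetric probability on $\Z^d\setminus\{0\}$ whose support
generates $\Z^d$. We assume throughout that
\begin{equation}\label{e:ass}
\Psi(\theta):=\sum_xq(x)(1-\cos\theta\cdot x)\sim D|\theta|^\alpha
\quad(\theta\to0),\qquad D>0,\quad 0<\alpha\le2,\quad\alpha<d,
\end{equation}
and we put
$$\gamma=d/\alpha-1>0 .$$
The main examples are the nearest neighbor walk in $d\ge3$, with $\alpha=2$
and $D=1/(2d)$, and $q(x)\sim C|x|^{-d-\alpha}$ with $\alpha<\min(2,d)$. Let
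$p_t$ be the law at time $t$ of the rate one walk with jump law $q$, and
$G(x)=\int_0^\infty p_t(x)dt$. Let $\bar p_t$ be the density on $\R^d$ with
Fourier transform $e^{-tD|\theta|^\alpha}$.

The voter model on $\{0,1\}^{\Z^d}$ has generator
$$Lg(\eta)=\sum_{y,z}q(z-y)\big(g(\eta^{y\leftarrow z})-g(\eta)\big),$$
where $\eta^{y\leftarrow z}$ is $\eta$ with $\eta(y)$ replaced by $\eta(z)$.
Its semigroup is denoted by $P_t$. For finite $A\subset\Z^d$ put
$\eta_A=\prod_{x\in A}\eta(x)$. Let $A_t$ be the set of positions of
coalescing walks started from $A$, and $|A_\infty|=\lim_t|A_t|$. Then
(\cite{L}, Chapter V)
\begin{equation}\label{e:dual}
P_t\eta_A=E\,\eta_{A_t},\qquad \nu_u(\eta_A)=E\,u^{|A_\infty|}.
\end{equation}
The invariant measure $\nu_u$ is obtained by giving independent
Bernoulli$(u)$ opinions to the classes of sites whose walks coalesce.

We fix $\rho\in(0,1)$ and write $\nu=\nu_\rho$. Two walks from $0$ and $x$
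meet with probability $G(x)/G(0)$, hence
\begin{equation}\label{e:cov}
\Cov_\nu(\eta(0),\eta(x))=\frac{\rho(1-\rho)}{G(0)}\,G(x)
=\frac{\rho(1-\rho)}{G(0)(2\pi)^d}\int_{[-\pi,\pi]^d}
\frac{e^{i\theta\cdot x}}{\Psi(\theta)}\,d\theta .
\end{equation}
The opinion at $x$ flips at rate
$\lambda_x(\eta)=\sum_yq(y-x)\UNO\{\eta(y)\ne\eta(x)\}\le1$. By
\eqref{e:cov}, its mean is $\bar\lambda=2\rho(1-\rho)/G(0)$.

Let $\Pn$ be the Banach space of polynomials $\sum_{|A|\le n}g_A\eta_A$ with
norm $\sum|g_A|<\infty$. The operator $L$ is bounded on $\Pn$. A function is
\emph{local} if it depends on finitely many sites, and then it belongs to
some $\Pn$. We write $\partial_yg$ for the value of $g$ with $\eta(y)=1$
minus its value with $\eta(y)=0$. For $x\in(\Z^d)^j$ we put
$\partial^j_x=\partial_{x_1}\cdots\partial_{x_j}$. This is zero if two
coordinates of $x$ coincide.

\begin{defn}
For a local function $f$, let $F(u)=\nu_u(f)$. The \emph{rank} of $f$ at
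$\rho$ is
$$k=\inf\{j\ge1:F^{(j)}(\rho)\ne0\}\in\{1,2,\dots,\infty\}.$$
If $k<\infty$, we put $F_k=F^{(k)}(\rho)/k!$.
\end{defn}

\begin{lem}\label{l:basic}
(a) The measure $\nu$ is mixing under translations and charges every cylinder
set. The function $F$ is a polynomial, and every polynomial arises from some
local $f$.

\noindent
(b) For $g\in\Pn$, local $f$ and $j\ge1$, as $t\to\infty$,
$$\|P_tg-\nu g\|_2\to0,\qquad
\sum_{x\in(\Z^d)^j}\nu(\partial^j_xP_tf)\to F^{(j)}(\rho).$$
\end{lem}

\subsection{A Gaussian $\mathcal S'$-random variable and its Wick powers}

Let $X$ be the centered Gaussian $\mathcal S'$-random variable with
\begin{equation}\label{e:X}
E\langle X,\varphi\rangle^2
=\frac{\rho(1-\rho)}{G(0)D(2\pi)^d}\int_{\R^d}
\frac{|\widehat\varphi(\theta)|^2}{|\theta|^{\alpha}}\,d\theta
=\kappa\iint\frac{\varphi(x)\varphi(y)}{|x-y|^{d-\alpha}}\,dxdy,
\end{equation}
where $\widehat\varphi(\theta)=\int e^{i\theta\cdot x}\varphi(x)dx$ and
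$$\kappa=\frac{\rho(1-\rho)}{G(0)D}\,
\frac{\Gamma((d-\alpha)/2)}{2^\alpha\pi^{d/2}\Gamma(\alpha/2)} .$$
Put $X_\varepsilon=X*\bar p_\varepsilon$, defined in $L^2$. Let
$\wick{X_\varepsilon(z)^k}$ be the monic Hermite polynomial of degree $k$
for the variance $EX_\varepsilon(0)^2$, evaluated at $X_\varepsilon(z)$. If
$k(d-\alpha)<d$, the Wick power $Y_k$ of $X$ is defined by
\begin{equation}\label{e:wick}
\langle Y_k,\varphi\rangle=L^2\text{-}\lim_{\varepsilon\to0}
\int\varphi(z)\,\wick{X_\varepsilon(z)^k}\,dz,\qquad\varphi\in\mathcal T .
\end{equation}
The limit is a $k$-fold Wiener--It\^o integral and does not depend on the
mollifier \cite{D}. It has covariance kernel
$k!\kappa^k|x-y|^{-k(d-\alpha)}$, and it is not Gaussian if $k\ge2$. For
$d=1$ the process $(\langle Y_k,\UNO_{[0,t]}\rangle)_{t\ge0}$ is a positive
multiple of the Hermite process of order $k$ with parameter
$H=1-k(1-\alpha)/2$ \cite{D,T2}. The case $k=2$ is the Rosenblatt process
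with $H=\alpha$, as in Theorem 3.2 of \cite{BGT}.

We denote by $W$ a standard white noise on $\R^d$, independent of $X$.

\subsection{Martingales}

Let $(\eta_t)_{t\in\R}$ be the stationary voter model with marginal $\nu$.
For $g\in\Pn$,
$$M^g_t=P_{-t}g(\eta_t)-\nu g,\qquad t\le0,$$
is a martingale with terminal value $g(\eta_0)-\nu g$. By Lemma
\ref{l:basic}(b) it starts from $0$ at $-\infty$. It is a compensated Poisson
integral, which jumps by $\pm\partial_xP_{-t}g$ when the opinion at $x$
flips. Hence its predictable bracket satisfies
\begin{equation}\label{e:br}
\langle M^g\rangle_0-\langle M^g\rangle_{-s}
=\int_0^s\sum_x\big(\lambda_x(\partial_xP_tg)^2\big)(\eta_{-t})\,dt,
\qquad 0\le s\le\infty .
\end{equation}
For $r\ge2$, Kunita's inequality
$E|M_0|^r\le C(E\langle M\rangle_0^{r/2}+E\sum|\Delta M|^r)$
(\cite{A}, Theorem 4.4.23) and Minkowski's inequality give
\begin{equation}\label{e:kun}
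\|g-\nu g\|_r\le C\Big(\int_0^\infty\!\sum_x\|\partial_xP_tg\|_r^2dt\Big)^{1/2}
+C\Big(\int_0^\infty\!\sum_x\|\partial_xP_tg\|_r^rdt\Big)^{1/r}.
\end{equation}
We use the martingale central limit theorem (\cite{JS}, Section VIII.3) in
the following form. If $v$ is a constant and
\begin{equation}\label{e:mclt}
\langle M^{g_N}\rangle_0\to v\ \text{ in probability},\qquad
\int_0^\infty\sum_x\|\partial_xP_tg_N\|_4^4\,dt\to0,
\end{equation}
then $g_N-\nu g_N\Rightarrow\mathcal N(0,v)$ under $\nu$.

\section{Scaling limits of local observables}

Fix a local function $f$ of rank $k$. Note that
$$k(d-\alpha)-d=\alpha\big((k-1)\gamma-1\big).$$
If $(k-1)\gamma\le1$ we put $a=(k-1)\gamma/2$. Otherwise we fix $a>1/2$ so
close to $1/2$ that
$$a<\min\{(k-1)\gamma/2,\ (1+\gamma)/2,\ 3/4\},\qquad
\text{and}\quad a<1/\alpha\ \text{ if }\alpha<2 .$$
We need the weight and the mollified density
$$\omega_t(x)=1+|x|^{3\alpha/4}(1+t)^{-3/4},\qquad
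m_t(x)=\sum_yp_t(y-x)(\eta(y)-\rho).$$
The Appell polynomials $Q_{l,t}$ of $m_t(0)$ are defined by
$$Q_{0,t}=1,\qquad Q_{l,t}'=lQ_{l-1,t},\qquad
\nu\big(Q_{l,t}(m_t(0))\big)=0\quad(l\ge1).$$
For a Gaussian variable they would be the Hermite polynomials.

\begin{prop}\label{p:red}
If $\alpha=2$ and $a\ge1/2$, the limit
$b=\lim_{t\to\infty}\sum_xx\,\nu(\partial_xP_tf)\in\R^d$ exists. In the other
cases set $b=0$. Let
$$f^\circ=f-F(\rho)-\sum_{i=1}^db_i\big(\eta(e_i)-\eta(0)\big),$$
and let $2\le r<\infty$.

\noindent
(a) We have
$$\sum_x\omega_t(x)\|\partial_xP_tf^\circ\|_r=O(t^{-a}),\qquad
\|P_tf^\circ\|_r=O(t^{-a-\gamma/2}).$$
(b) If $(k-1)\gamma\le1$, there is $\delta>0$ such that
\begin{align*}
\big\|P_tf^\circ-F_kQ_{k,t}(m_t(0))\big\|_r&=O(t^{-k\gamma/2-\delta}),\\
\sum_x\big\|\partial_xP_tf^\circ-kF_k\,p_t(x)Q_{k-1,t}(m_t(0))\big\|_r
&=O(t^{-a-\delta}).
\end{align*}
\end{prop}

Define
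$$S_N(\varphi)=\sum_{x\in\Z^d}\varphi(x/N)\big(\tau_xf-F(\rho)\big),\qquad
J_t=\sum_{y\in\Z^d}\tau_{-y}\partial_yP_tf .$$
The second series converges uniformly. The following theorem is our main
result.

\begin{thm}\label{t:main}
Assume \eqref{e:ass}. Let $0<\rho<1$, let $f$ be a local function of rank $k$
at $\rho$, and let $\varphi\in\mathcal T$. The following hold under
$\nu_\rho$ as $N\to\infty$.

\noindent
(a) If $k(d-\alpha)<d$, then
$$N^{-d+k(d-\alpha)/2}S_N(\varphi)\Rightarrow F_k\langle Y_k,\varphi\rangle .$$
The convergence is joint, with the same $X$, for finitely many such pairs
$(f,\varphi)$.

\noindent
(b) If $k(d-\alpha)=d$, then
$$(N^d\log N)^{-1/2}S_N(\varphi)\Rightarrow\sigma\langle W,\varphi\rangle,
\qquad\sigma^2=k!\,F_k^2\,\kappa^k\,\frac{2\pi^{d/2}}{\Gamma(d/2)} .$$
(c) If $k(d-\alpha)>d$, including $k=\infty$, then
$$N^{-d/2}S_N(\varphi)\Rightarrow\langle\sigma W+b\cdot\nabla X,\varphi\rangle,
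\qquad\sigma^2=\int_0^\infty\nu(\lambda_0J_t^2)\,dt<\infty .$$
Moreover, $\sigma=0$ if and only if $f$ is a constant plus a finite sum of
functions $\tau_xg-g$ with $g$ local.
\end{thm}

In (c) we can have $b\ne0$ only if $\alpha=2$. Then $b\cdot\nabla X$ has a
bounded spectral density, so it extends to test functions in $L^2(\R^d)$.

\section{Interface area and Hermite processes}

Consider the nearest neighbor model in $d\ge3$. Let $I_N$ be the number of
edges $\{x,x+e_i\}$, $x\in\{1,\dots,N\}^d$, $1\le i\le d$, whose endpoints
disagree. It corresponds to
$f=\sum_i\UNO\{\eta(0)\neq\eta(e_i)\}$, for which
$$F(u)=2d\,u(1-u)/G(0).$$
The rank is $1$ if $\rho\ne1/2$, and $2$ if $\rho=1/2$. Since $F$ is not
constant, $f$ is not a constant plus a sum of gradients. Theorem \ref{t:main}
therefore gives the next corollary.

\begin{cor}\label{c:area}
If $d=3$ and $\rho=1/2$, then
$$N^{-2}(I_N-EI_N)\Rightarrow-\frac6{G(0)}\langle Y_2,\UNO_{[0,1]^3}\rangle .$$
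In all other cases $I_N-EI_N$ has a nondegenerate Gaussian limit. The norming
is $N^{(d+2)/2}$ if $\rho\ne1/2$. For $\rho=1/2$ it is $N^2\sqrt{\log N}$ if
$d=4$, and $N^{d/2}$ if $d\ge5$.
\end{cor}

By the joint convergence in Theorem \ref{t:main}(a), in the non Gaussian case
the fluctuation of the area is asymptotically a function of the macroscopic
fluctuations of the opinions.

In one dimension the convergence is functional.

\begin{cor}\label{c:herm}
Let $d=1$, let $f$ have finite rank $k$, and let $1-1/k<\alpha<1$. Put
$H=1-k(1-\alpha)/2$ and
$$\xi^N_t=N^{-H}\sum_{x=1}^{Nt}\big(\tau_xf-F(\rho)\big)$$
for integer $Nt$, with linear interpolation. Then $\xi^N\Rightarrow K\xi$ in
$C([0,\tau])$ for each $\tau>0$, where $K\ne0$ and $\xi$ is the Hermite
process of order $k$ with parameter $H$.
\end{cor}

By Lemma \ref{l:basic}(a) there are observables of every rank, so all
$k\ge1$ and $H\in(1/2,1)$ occur. For example, if $\rho=1/2$ and
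$1/2<\alpha<1$, the number of changes of opinion along $[0,Nt]$ yields the
Rosenblatt process with $H=\alpha$.

\section{Additional comments}

\subsection{Rank and degree}

The rank has to be computed with the equilibrium measures, and it may differ
from the degree under product measures. For
$f=(\eta(0)-\rho)(\eta(e_1)-\rho)$ we have
$F'(\rho)=(1-2\rho)G(e_1)/G(0)$. So this product of two centered charges has
a Gaussian limit unless $\rho=1/2$. The reason is that the two ancestral
lines may merge into one, which cannot happen in the independent system of
\cite{BGT}.

\subsection{Gradients}

The term $b\cdot\nabla X$ does occur. For $\alpha=2$ and
$f=\eta(e_1)-\eta(0)$ we have $b=e_1$ and $\sigma=0$. If $f$ is a sum of
gradients and $b=0$, the limit in Theorem \ref{t:main}(c) is zero. We do not
study the smaller fluctuations in that case.

\subsection{Occupation times}

Cox and Griffeath \cite{CG} found the fluctuations of
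$\int_0^T\eta_t(0)dt$. Proposition \ref{p:red} suggests that
$\int_0^Tf(\eta_t)dt$ also has three regimes, separated by $k\gamma=1$. This
is not proved here.

\section{Proofs}

\noindent{\bf Proof of Lemma \ref{l:basic}}
We construct the coalescing walks from independent ones, deleting at each
meeting the walk with the larger label. Since $G(x)\to0$ as $|x|\to\infty$,
\eqref{e:dual} shows that $\nu$ is mixing. It also shows that
\begin{equation}\label{e:far}
\nu(\eta_B)-\rho^{|B|}\to0
\end{equation}
if $|B|$ is bounded and all distances between points of $B$ tend to infinity.

Finitely many walks can be moved far apart without meeting: choose $z$ with
$q(z)>0$ and move them one at a time in the direction $z$, the foremost one
first. Hence $P(|A_\infty|=|A|)>0$. So $\nu$ charges every cylinder, and
$u\mapsto\nu_u(\eta_A)$ is a polynomial of degree exactly $|A|$. This proves
(a).

It suffices to prove (b) for $f=g=\eta_A$. Let $A_t'$ be an independent copy
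of $A_t$. The distances between all the surviving walks of the two copies
tend to infinity in probability. By \eqref{e:far},
$$\nu\big((P_t\eta_A)^2\big)=E\,\nu(\eta_{A_t\cup A_t'})\to
\big(E\rho^{|A_\infty|}\big)^2 ,$$
which is the first assertion. Next, $\sum_x\partial^j_x\eta_{A_t}$ is the sum
of $\eta_{A_t\setminus\{x_1,\dots,x_j\}}$ over the ordered $j$-tuples of
distinct points of $A_t$. By \eqref{e:far} its mean tends to
$E[|A_\infty|\cdots(|A_\infty|-j+1)\rho^{|A_\infty|-j}]=F^{(j)}(\rho)$.
\qed

\bigskip
The proof of Proposition \ref{p:red} needs three lemmas. On $(\Z^d)^j$ we put
$|x|=\max_i|x_i|$, and we write $p_t$ also for $p_t^{\otimes j}$. Let
$$[v]_t=\sum_x\omega_t(x)|v(x)|,$$
and let $\pi v$ be the sum of $v$ over its last variable. The norm $[v]_t$ is
nonincreasing in $t$, and
$$[\pi v]_t\le[v]_t,\qquad[v*w]_t\le C[v]_t[w]_t .$$
Put $\nabla_iv=v(\cdot-e_i)-v$, and let $\nabla^l$ denote any product of $l$
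such differences.

\begin{lem}\label{l:ker}
On $\Z^d$ we have $|p_t|_\infty=O(t^{-1-\gamma})$ and
$[\nabla^lp_t]_t=O(t^{-l/\alpha})$, $l=0,1,2$.
\end{lem}

\noindent{\bf Proof}
The function $\Psi$ is comparable to $|\theta|^\alpha$ on $[-\pi,\pi]^d$, so
Fourier inversion gives the first bound. The usual truncation inequalities
for characteristic functions give, for $R\ge1$,
$$\sum_{|x|>R}p_t(x)\le CtR^{-\alpha},\qquad\sum_{|x|>R}q(x)\le CR^{-\alpha},
\qquad\sum_{|x|\le R}|x|^2q(x)\le CR^{2-\alpha}.$$
The first of these implies $[p_t]_t\le C$.

Let $t\ge1$ and $R=t^{1/\alpha}$. As in \cite{SSW}, we write $p_t=p'*p''$,
where $p'$ is the law of the sum of the jumps of size at most $R$. Its
Fourier transform is $e^{-\Phi}$, where $\Phi(\theta)\ge C^{-1}|R\theta|^\alpha-C$,
and the derivatives of $\Phi$ of order $i\ge1$ are bounded by
$C(i)R^i(1+|R\theta|)$. Integrating by parts $d+3$ times in the inversion
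formula, we get
$$|\nabla^lp'(x)|\le CR^{-d-l}(1+|x|/R)^{-d-3}.$$
Hence $[\nabla^lp']_t\le CR^{-l}$. Finally $[p'']_t\le C$, because $p''$ is
the law of a difference of two variables with laws $p_t$ and $p'$.
\qed

\begin{lem}\label{l:heat}
On $(\Z^d)^j$ let $v(t)=p_t*v(0)+\int_0^tp_{t-s}*h(s)ds$, where
$[v(0)]_0<\infty$ and $[h(t)]_t=O(t^{-1-c})$, $c>0$. Let
$M=\lim_t\sum_xv(t,x)$ and $c_0=\min(3/4,1/\alpha)$.

\noindent
(a) If $c<c_0$, then $[v(t)-Mp_t]_t=O(t^{-c})$.

\noindent
(b) If $\alpha=2$, $j=1$ and $1/2<c<3/4$, then $b=\lim_t\sum_xxv(t,x)$ exists,
and $[v(t)-Mp_t-b\cdot\nabla p_t]_t=O(t^{-c})$.
\end{lem}

\noindent{\bf Proof}
Let $t\ge4$, $t/4\le u\le t$, $\beta=3\alpha/4$ and $z=|x|t^{-1/\alpha}$.
Lemma \ref{l:ker} gives
\begin{equation}\label{e:shift}
[p_u(\cdot-x)-p_u]_t\le C(z^{\beta\wedge1}+z^\beta).
\end{equation}
Indeed, for $z\le1$ we telescope along a lattice path from $0$ to $x$, and
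for $z>1$ we bound the two terms separately. Averaging \eqref{e:shift} over
$x$ with law $p_s$ bounds $[p_{u+s}-p_u]_t$ by $C((1+s)/t)^{c_0}$ for
$s\le t/2$. Therefore
$$[p_{t-s}(\cdot-x)-p_t]_t\le C\Big(\frac{1+s}t\Big)^{c_0}\omega_s(x),
\qquad s\le t/2 .$$
We have $M=\sum v(0)+\int_0^\infty\sum h(s)ds$. Splitting the integrals at
$t/2$, we obtain
$$[v(t)-Mp_t]_t\le Ct^{-c_0}\Big(1+\int_0^{t/2}(1+s)^{c_0-1-c}ds\Big)
+C\int_{t/2}^\infty s^{-1-c}ds,$$
which proves (a).

In case (b), $\sum_x|x||h(s,x)|=O(s^{-1/2-c})$ is integrable. As the walk is
centered, $b$ exists and equals $\sum xv(0)+\int_0^\infty\sum xh(s)ds$.
Telescoping to second order gives
$[p_u(\cdot-x)-p_u-x\cdot\nabla p_u]_t\le Cz^{3/2}$. Averaging over $x$ gives
$[p_{u+s}-p_u]_t\le C((1+s)/t)^{3/4}$. Since
$\nabla(p_t-p_{t-s})=\nabla p_{t/4}*(p_{3t/4}-p_{3t/4-s})$, it follows that
$$[p_{t-s}(\cdot-x)-p_t-x\cdot\nabla p_t]_t
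\le C\Big(\frac{1+s}t\Big)^{3/4}\omega_s(x),\qquad s\le t/2 .$$
We conclude as before, with $3/4$ in place of $c_0$. The only new term is
$[\nabla p_t]_t\int_{t/2}^\infty\sum|x||h(s)|ds=O(t^{-c})$.
\qed

\bigskip
We next commute derivatives with $L$. Let $x\in(\Z^d)^j$ have distinct
coordinates, let $A=\{x_1,\dots,x_j\}$, and let $x^{i\to y}$ be $x$ with
$x_i$ replaced by $y$. Apply $\partial^j_x$ to the function
$\eta\mapsto g(\eta^{y\leftarrow z})$, $y\ne z$. The result is $0$ if
$y\in A$, and it is $(\partial^j_xg)(\eta^{y\leftarrow z})$ if $y,z\notin A$.
If $y\notin A$ and $z=x_i$, it is
$$(\partial^j_xg)(\eta^{y\leftarrow z})+\partial^j_{x^{i\to y}}g
+(1-2\eta(x_i))\,\partial^{j+1}_{(x,y)}g,$$
as one checks on the monomials $1,\eta(y),\eta(z),\eta(y)\eta(z)$. Summing
with the rates $q(z-y)$ we get
\begin{equation}\label{e:comm}
\partial^j_xLg=L\partial^j_xg+(\Delta_j\partial^jg)(x)
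+\sum_{i=1}^j(1-2\eta(x_i))\sum_yq(y-x_i)\,\partial^{j+1}_{(x,y)}g,
\end{equation}
where $\Delta_j$ is the generator of $j$ independent walks.

The function $\partial^jg$ vanishes on the diagonals. So in \eqref{e:comm}
$\Delta_j$ acts as the generator of the walks killed at their first meeting,
whose kernel is at most $p_t$. This operator commutes with $L$, and $P_t$ is
a contraction in $L^r(\nu)$. Hence Duhamel's formula shows that, for
$g\in\Pn$, the functions $w_j(t,x)=\|\partial^j_xP_tg\|_r$ satisfy
\begin{equation}\label{e:duh}
w_j(t)\le p_{t-s}*w_j(s)+\int_s^tp_{t-u}*Bw_{j+1}(u)\,du,\qquad s\le t,
\end{equation}
where $Bw(x)=\sum_i\sum_yq(y-x_i)w(x,y)$ and $w_{n+1}=0$. By Lemma
\ref{l:ker}, applied to the last variable,
\begin{equation}\label{e:B}
B(p_u*\mu)\le C(1+u)^{-1-\gamma}\,p_u*\pi\mu\qquad\text{for }\mu\ge0 .
\end{equation}

The following inequality gains a factor $t^{-\gamma/2}$ when the derivatives
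of $g$ are spread over distances of order $t^{1/\alpha}$.

\begin{lem}\label{l:poin}
Let $g\in\Pn$, $t\ge1$, $r\ge2$, and suppose that
$\|\partial^j_xg\|_r\le p_t*\mu_j(x)$ with $\mu_j\ge0$, $1\le j\le n$. Put
$$K=\sum_{j\ge1}t^{-(j-1)\gamma}|\mu_j|_1,\qquad
K'=\sum_x\|\partial_xg\|_r+\sum_{j\ge2}t^{-(j-1)\gamma}|\mu_j|_1\le K .$$
Then $\|g-\nu g\|_r\le C(n,r)\,t^{-\gamma/2}(K')^{1/r}K^{1-1/r}$.
\end{lem}

\noindent{\bf Proof}
By \eqref{e:duh}, \eqref{e:B} and downward induction on $j$, we have
$w_j(s)\le p_{t+s}*\mu_j'$ for all $s\ge0$, where $\mu'_{n+1}=0$ and
$\mu_j'=\mu_j+Ct^{-\gamma}\pi\mu'_{j+1}$. In particular,
$$|w_1(s)|_\infty\le C(t+s)^{-1-\gamma}K .$$
Using \eqref{e:duh} once more,
$$|w_1(s)|_1\le|w_1(0)|_1+Ct^{-\gamma}|\mu_2'|_1\le CK' .$$
So the two integrals in \eqref{e:kun} are at most $CK'Kt^{-\gamma}$ and
$CK'K^{r-1}t^{1-(r-1)(1+\gamma)}$. The lemma follows, since $K'\le K$ and
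$(r-1)(1+\gamma)-1\ge r\gamma/2$.
\qed

\bigskip
Taking $g=m_t(0)$ and $\mu_1=\delta_0$ we obtain
$\|m_t(0)\|_r=O(t^{-\gamma/2})$ for all $r$. The coefficients of Appell
polynomials are polynomials in the moments, so by scaling
\begin{equation}\label{e:app}
\|Q_{l,t}(m_t(0))\|_r=O(t^{-l\gamma/2}).
\end{equation}

\noindent{\bf Proof of Proposition \ref{p:red}}
Let $f\in\Pn$. For $j\ge1$ put
$$w_j(t,x)=\|\partial^j_xP_tf\|_r,\qquad v_j(t,x)=\nu(\partial^j_xP_tf),\qquad
\tilde w_j(t,x)=\|\partial^j_xP_tf-v_j(t,x)\|_r .$$
Since $|\partial^j_xP_t\eta_A|\le P(x_1,\dots,x_j\in A_t)$, Lemma \ref{l:ker}
gives
\begin{equation}\label{e:apr}
[w_j(t)]_t\le C .
\end{equation}

\emph{Step 1: three estimates.}
By \eqref{e:duh} with $s=t/2$ and \eqref{e:B},
\begin{equation}\label{e:dom}
w_j(t)\le p_{t/2}*\mu_j(t),
\end{equation}
where $\mu_{n+1}=0$ and
$$\mu_j(t)=w_j(t/2)+C\int_{t/2}^t(1+u)^{-1-\gamma}\,
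p_{(t-u)/2}*\pi\mu_{j+1}(u)\,du .$$
Hence
\begin{equation}\label{e:1}
[\mu_j(t)]_t\le[w_j(t/2)]_{t/2}
+C(1+t)^{-\gamma}\sup_{t/2\le u\le t}[\mu_{j+1}(u)]_u .
\end{equation}

Fix $x$ and let $g=\partial^j_xP_tf$. By \eqref{e:dom}, the derivatives of
$g$ of order $l$ are dominated by the convolution of $p_{t/2}$ with a measure
of mass $(p_{t/2}*\pi^l\mu_{j+l}(t))(x)$. We apply Lemma \ref{l:poin} and sum
over $x$ with the weight $\omega_t$. For $t\ge2$ this gives
\begin{equation}\label{e:2}
[\tilde w_j(t)]_t\le Ct^{-\gamma/2}\sum_{l\ge1}t^{-(l-1)\gamma}[\mu_{j+l}(t)]_t .
\end{equation}

Finally, let $h_j=\frac{d}{dt}v_j-\Delta_jv_j$ on all of $(\Z^d)^j$. Off the
diagonals, \eqref{e:comm} and the invariance of $\nu$ give
$|h_j|\le Bw_{j+1}$. On the diagonals $v_j=0$, so there
$$|h_j(t,x)|\le\sum_{i\ne l}\UNO\{x_i=x_l\}\sum_yq(y-x_l)\,w_j(t,x^{i\to y}).$$
In each term the weight $\omega_t(x)$ is determined by the coordinates other
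than $x_i$. Using \eqref{e:dom}, and summing over $y$ as in \eqref{e:B}, we
get
\begin{equation}\label{e:3}
[h_j(t)]_t\le C(1+t)^{-1-\gamma}
\big(\UNO\{j\ge2\}[\mu_j(t)]_t+[\mu_{j+1}(t)]_t\big).
\end{equation}
By Lemma \ref{l:basic}(b), the total mass of $v_j(t)$ tends to
$F^{(j)}(\rho)$.

\emph{Step 2: proof of (a).}
Let $a_j=(a-(j-1)\gamma/2)^+$, so that $a_j-\gamma/2\le a_{j+1}\le a_j$. If
$a_j>0$, then $j<k$ and $F^{(j)}(\rho)=0$. By the choice of $a$ we have
$a_j<c_0$, except in the case $j=1$, $\alpha=2$, $a\ge1/2$. Leaving that case
aside, we prove by downward induction on $j$ that, for some $\delta>0$,
\begin{equation}\label{e:ind}
[w_j(t)]_t+[\mu_j(t)]_t=O(t^{-a_j}),\qquad
[v_j(t)-F^{(j)}(\rho)p_t]_t=O(t^{-a_j-\delta}).
\end{equation}

For $j>n$ all terms vanish. Assume \eqref{e:ind} for the indices larger than
$j$. Then \eqref{e:2} gives $[\tilde w_j(t)]_t=O(t^{-a_j})$. Suppose that
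$[w_j(t)]_t=O(t^{-c})$ for some $c\in[0,a_j]$. This holds for $c=0$ by
\eqref{e:apr}. By \eqref{e:1} and \eqref{e:3},
$$[\mu_j(t)]_t=O(t^{-c}),\qquad
[h_j(t)]_t=O\big(t^{-1-\min(c+\gamma,\ a_j+\gamma/2)}\big).$$
If $c<a_j$, then $F^{(j)}(\rho)=0$, and Lemma \ref{l:heat}(a) gives
$[v_j(t)]_t=O(t^{-c'})$ with $c'=\min(c+\gamma,a_j)$. Since
$w_j\le|v_j|+\tilde w_j$, we can replace $c$ by $c'$. After finitely many
steps $c=a_j$, which is the first part of \eqref{e:ind}. One more application
of Lemma \ref{l:heat}(a), with exponent $a_j+\delta<c_0$ and
$\delta\le\gamma/2$, gives the second part.

In the excluded case, \eqref{e:ind} has been proved for all $j\ge2$. So
\eqref{e:2} and \eqref{e:3} give $[\tilde w_1(t)]_t=O(t^{-a})$ and
$[h_1(t)]_t=O(t^{-1-a-\gamma/2})$. By Lemma \ref{l:heat}(b), $b$ exists and
$[v_1(t)-b\cdot\nabla p_t]_t=O(t^{-a-\delta})$. Replacing $f$ by $f^\circ$
subtracts $b\cdot\nabla p_t$ from $v_1(t)$. It changes neither $\tilde w_1$
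nor the derivatives of order $j\ge2$. Together with \eqref{e:1}, this gives
\eqref{e:ind} for $f^\circ$ and $j=1$.

Thus in all cases \eqref{e:ind} holds for $f^\circ$ and all $j\ge1$. The
first bound in (a) is the case $j=1$. The second follows from Lemma
\ref{l:poin} for $g=P_tf^\circ$, with $K=O(t^{-a})$.

\emph{Step 3: proof of (b).}
Now $a_j=(k-j)^+\gamma/2$. Write $Q=Q_{k,t}$ and $m=m_t(0)$. For
$1\le j\le k$ and $x$ with distinct coordinates,
$$\partial^j_xQ(m)=p_t(x)\int_{[0,1]^j}
Q^{(j)}\Big(m+\sum_i(s_i-\eta(x_i))p_t(x_i)\Big)ds .$$
The shift in the argument is $O(t^{-1-\gamma})$, and so is the mass of $p_t$
on the diagonals. Taylor's formula and \eqref{e:app} give, for $t\ge2$,
\begin{equation}\label{e:dQ}
\begin{gathered}
\|\partial^j_xQ(m)\|_r\le Ct^{-(k-j)\gamma/2}p_t(x),\\
\sum_x\big\|\partial^j_xQ(m)-p_t(x)Q^{(j)}(m)\big\|_r\le Ct^{-(k-j)\gamma/2-1}.
\end{gathered}
\end{equation}

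Let $g_t=P_tf^\circ-F_kQ(m)$, so that $\nu g_t=0$. We have
$\nu Q^{(j)}(m)=0$ for $j<k$, and $F_kQ^{(k)}=F^{(k)}(\rho)$. Hence
\eqref{e:ind} and \eqref{e:dQ} imply
\begin{equation}\label{e:mean}
\sum_x|\nu(\partial^j_xg_t)|=O(t^{-(k-j)\gamma/2-\delta}),\qquad0\le j\le k .
\end{equation}
Together with \eqref{e:dom}, they also imply
\begin{equation}\label{e:dom2}
\|\partial^j_xg_t\|_r\le(p_{t/2}*\tilde\mu_j(t))(x),\qquad
|\tilde\mu_j(t)|_1=O(t^{-(k-j)\gamma/2}),\qquad j\ge1 .
\end{equation}
We claim that for each $j\ge0$ there is $\delta_j>0$ such that
\begin{equation}\label{e:claim}
\sum_x\|\partial^j_xg_t\|_r=O(t^{-(k-j)\gamma/2-\delta_j}).
\end{equation}
For $j>k$ this follows from \eqref{e:apr}, with $\delta_j=\gamma/2$. Let
$j\le k$ and assume the claim for $j+1$. Apply Lemma \ref{l:poin} to
$\partial^j_xg_t$, using \eqref{e:dom2} as in Step 1, and denote its
constants by $K_x$ and $K'_x$. Then
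$$\sum_xK_x=O(t^{-(k-j-1)\gamma/2}),\qquad
\sum_xK'_x=O\big(t^{-(k-j-1)\gamma/2-\min(\delta_{j+1},\gamma/2)}\big).$$
By H\"older's inequality in $x$,
$$\sum_x\|\partial^j_xg_t-\nu(\partial^j_xg_t)\|_r
=O\big(t^{-(k-j)\gamma/2-\min(\delta_{j+1},\gamma/2)/r}\big).$$
With \eqref{e:mean} this proves \eqref{e:claim}. The case $j=0$ is the first
assertion of (b). The case $j=1$ and \eqref{e:dQ} give the second.
\qed

\bigskip
We also need the Gaussian limit of the mollified density. Part (a) below is a
version of the results of \cite{BG,HSt,Z,Dr}. We prove it in the form
required here.

\begin{lem}\label{l:lin}
(a) Let $g_N=\sum_x\psi_N(x)(\eta(x)-\rho)$, where
$|\psi_N|_1\le CN^{(d-\alpha)/2}$ and $|\psi_N|_\infty\le CN^{-(d+\alpha)/2}$.
If $\Var g_N\to v$, then \eqref{e:mclt} holds. Moreover, the part of the
bracket coming from $[-s,0]$ is at most $CsN^{-\alpha}$.

\noindent
(b) Let $\varepsilon>0$, $s=\varepsilon N^\alpha$, and
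$\varphi_N\to\varphi$ in $L^1(\R^d)$. Then
$$N^{l(d-\alpha)/2}\int\varphi_N(z)\,Q_{l,s}\big(m_s(\lfloor Nz\rfloor)\big)dz
\Rightarrow\int\varphi(z)\,\wick{X_\varepsilon(z)^l}\,dz,$$
jointly for finitely many choices of $l$ and $(\varphi_N)$. Here $N$ need not
be an integer.
\end{lem}

\noindent{\bf Proof}
(a) The function $y_t(x)=(\partial_xP_tg_N)^2=(p_t*\psi_N(x))^2$ is
deterministic. By Lemma \ref{l:ker},
$$|y_t|_1\le\ell_t:=CN^{d-\alpha}(N^\alpha+t)^{-1-\gamma},\qquad
|y_t|_\infty\le CN^{-d}\ell_t .$$
We have $\ell_t\le CN^{-\alpha}$ and $\int_0^\infty\ell_tdt\le C$. This gives
the last assertion and the second condition in \eqref{e:mclt}. By mixing,
$\Cov_\nu(\lambda_0,\lambda_x)\to0$ as $|x|\to\infty$. Hence for each
$\delta>0$,
$$\Big\|\sum_xy_t(x)(\lambda_x-\bar\lambda)\Big\|_2^2
\le\ell_t^2\big(\delta+C(\delta)N^{-d}\big).$$
So by \eqref{e:br} the difference between the bracket and its mean
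$\Var g_N$ tends to $0$ in $L^2$.

(b) Let $X^N(z)=N^{(d-\alpha)/2}m_s(\lfloor Nz\rfloor)$. The spectral density
of $m_s$ is that of \eqref{e:cov} multiplied by $e^{-2s\Psi}$. By
\eqref{e:ass} and dominated convergence, the covariance of $X^N$ converges to
that of $X_\varepsilon$. Also,
$$\|X^N(z)-X^N(z')\|_2\le C(\varepsilon)(|z-z'|+1/N).$$
By (a), the finite-dimensional distributions of $X^N$ converge to those of
$X_\varepsilon$. All moments of $X^N(0)$ are bounded, so they converge, and
the Appell polynomials of $X^N(0)$ converge to the Hermite polynomials of
$X_\varepsilon(0)$. By the last display, the moment bounds and H\"older's
inequality, the integrals in (b) can be approximated in $L^2$ by finite
Riemann sums, uniformly in large $N$. These sums converge in law.
\qed

\bigskip
\noindent{\bf Proof of Theorem \ref{t:main}}
For $\psi\in\ell^1(\Z^d)$ let $S[\psi]=\sum_x\psi(x)\tau_xf^\circ$. We have
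\begin{equation}\label{e:dS}
\partial_xP_tS[\psi]=\sum_y\psi(x-y)\,\tau_{x-y}\partial_yP_tf^\circ .
\end{equation}
By Young's inequality and Proposition \ref{p:red}(a),
\begin{equation}\label{e:young}
\sum_x\|\partial_xP_tS[\psi]\|_r^r\le C|\psi|_r^r(1+t)^{-ar}.
\end{equation}
Using \eqref{e:br} and Proposition \ref{p:red}(a) again, for $s\ge1$ we get
\begin{equation}\label{e:split}
\begin{gathered}
E\big(S[\psi](\eta_0)-P_sS[\psi](\eta_{-s})\big)^2
\le C|\psi|_2^2\int_0^s(1+t)^{-2a}dt,\\
\|P_sS[\psi]\|_2^2\le C|\psi|_1^2s^{-2a-\gamma}.
\end{gathered}
\end{equation}
Let $B_N$ be the norming in the theorem, that is, $N^{d-k(d-\alpha)/2}$,
$(N^d\log N)^{1/2}$ or $N^{d/2}$. If $b\ne0$, then $\alpha=2$, we are in case
(b) or (c), and \eqref{e:cov} gives
\begin{equation}\label{e:grad}
\Var\sum_x\psi(x)\big(\eta(x+e_i)-\eta(x)\big)\le C|\psi|_2^2 .
\end{equation}
Taking $s=N^\alpha$ in \eqref{e:split}, in all three cases we obtain
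\begin{equation}\label{e:var}
\Var\sum_x\psi(x)\tau_xf\le CB_N^2\big(N^{-d}|\psi|_2^2+N^{-2d}|\psi|_1^2\big),
\qquad N\ge2 .
\end{equation}
Hence $\limsup_N\|S_N(\varphi)\|_2/B_N\le C(\|\varphi\|_{L^1}+\|\varphi\|_{L^2})$
for $\varphi\in\mathcal T$. The limit fields satisfy a bound of the same
form. So we may assume that $\varphi\in C_c^\infty(\R^d)$. From now on
$S=S[\varphi(\cdot/N)]$.

\emph{Case (a).}
Here $S=S_N(\varphi)$ and $2a=(k-1)\gamma<1$. Let $s=\varepsilon N^\alpha$.
By \eqref{e:split},
$$\limsup_NB_N^{-2}E\big(S(\eta_0)-P_sS(\eta_{-s})\big)^2\le C\varepsilon^{1-2a}.$$
By Proposition \ref{p:red}(b), for fixed $\varepsilon$,
$$\Big\|P_sS-F_k\sum_x\varphi(x/N)Q_{k,s}(m_s(x))\Big\|_2
\le CN^ds^{-k\gamma/2-\delta}=o(B_N).$$
By Lemma \ref{l:lin}(b),
$$B_N^{-1}\sum_x\varphi(x/N)Q_{k,s}(m_s(x))
\Rightarrow\int\varphi(z)\,\wick{X_\varepsilon(z)^k}\,dz .$$
Letting $\varepsilon\to0$ and using \eqref{e:wick} we obtain (a). The same
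$s$ serves for finitely many pairs $(f,\varphi)$, which gives the joint
convergence.

\emph{Preparation for (b) and (c).}
Now $a\ge1/2$. By \eqref{e:young} with $r=4$, $S/B_N$ satisfies the second
condition in \eqref{e:mclt}. The bracket of $S$ is
$N^d\int_0^\infty\Gamma_N(t)(\eta_{-t})dt$, where
\begin{equation}\label{e:Gam}
\Gamma_N(t)=N^{-d}\sum_x\lambda_x(\partial_xP_tS)^2,\qquad
\nu\Gamma_N(t)\le C(1+t)^{-2a}.
\end{equation}
The function $J_t$ does not change if $f$ is translated, so it is the same
for $f$ and $f^\circ$. In \eqref{e:dS} we replace $\varphi((x-y)/N)$ by
$\varphi(x/N)$. By Proposition \ref{p:red}(a), for $t\le N^\alpha$,
\begin{align*}
\Big(N^{-d}\sum_x\|\partial_xP_tS-\varphi(x/N)\tau_xJ_t\|_2^2\Big)^{1/2}
&\le C\sum_y\Big(\frac{|y|}N\wedge1\Big)\|\partial_yP_tf^\circ\|_2\\
&\le C\Big(\frac{1+t}{N^\alpha}\Big)^{c_0}(1+t)^{-a}.
\end{align*}
By the Cauchy--Schwarz inequality,
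\begin{equation}\label{e:Gam2}
\Big\|\Gamma_N(t)-N^{-d}\sum_x\varphi(x/N)^2\lambda_x\tau_xJ_t^2\Big\|_1
\le C\Big(\frac{1+t}{N^\alpha}\Big)^{c_0}(1+t)^{-2a}.
\end{equation}

\emph{Case (c).}
For fixed $t$, \eqref{e:Gam2} and the ergodic theorem give
$\Gamma_N(t)\to\nu(\lambda_0J_t^2)\int\varphi^2$ in $L^1(\nu)$. Since $2a>1$,
\eqref{e:Gam} and dominated convergence show that $\sigma^2<\infty$ and that
the bracket of $N^{-d/2}S$ tends to $\sigma^2\int\varphi^2$ in $L^1$. This
proves the convergence if $b=0$.

If $b\ne0$, summation by parts shows that
$g_N=N^{-d/2}(S_N(\varphi)-S)$ satisfies the assumptions of Lemma
\ref{l:lin}(a), with $\alpha=2$ and, by \eqref{e:cov},
$v=E\langle X,b\cdot\nabla\varphi\rangle^2$. For fixed $s$, the bracket of
$g_N$ over $[-s,0]$ tends to $0$. The bracket of $N^{-d/2}S$ over
$(-\infty,-s]$ has mean at most $Cs^{1-2a}$. By the Cauchy--Schwarz
inequality, the mutual bracket of the two martingales tends to $0$ in $L^1$.
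Hence their sum satisfies \eqref{e:mclt} with limit
$\sigma^2\int\varphi^2+v$, as required.

If $f$ is a constant plus a sum of gradients, then $J_t=0$ for all $t$, and
$\sigma=0$. Conversely, suppose that $\sigma=0$. The map $t\mapsto J_t$ is
continuous in the supremum norm and $\nu$ charges all cylinders, so
$\lambda_0J_0^2\equiv0$. Now $J_0$ does not depend on $\eta(0)$, while
flipping $\eta(0)$ changes $\lambda_0$ into $1-\lambda_0$. Hence
$J_0\equiv0$. Write $f=\sum_Af_A\eta_A$. For $0\in A$, the coefficient of
$\eta_{A\setminus\{0\}}$ in $J_0$ is $\sum_yf_{A+y}$. All these sums vanish,
so $f$ is a constant plus a linear combination of functions
$\tau_y\eta_A-\eta_A$.

\emph{Case (b).}
Here $a=1/2$ and $k\gamma=d/\alpha$. By \eqref{e:grad} it suffices to treat
$S$. By \eqref{e:split},
$$\int_{N^\alpha}^\infty\nu\Gamma_N(t)dt=N^{-d}\|P_{N^\alpha}S\|_2^2\le C.$$
So by \eqref{e:Gam} the times outside $[\log N,N^\alpha/\log N]$ contribute
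at most $C\log\log N$ to $\int_0^\infty\nu\Gamma_N(t)dt$. Define the
stationary field
$$U(z)=kF_k\int\bar p_1(y-z)\,\wick{X_1(y)^{k-1}}\,dy .$$
We will show that
\begin{equation}\label{e:crit}
t\,\Gamma_N(t)\to\bar\lambda\,EU(0)^2\int\varphi^2\quad\text{in }L^1(\nu),
\quad\text{whenever }t\to\infty\text{ and }t/N^\alpha\to0 .
\end{equation}
The convergence is then uniform on $[\log N,N^\alpha/\log N]$. So the bracket
of $S/B_N$ tends to $\alpha\bar\lambda EU(0)^2\int\varphi^2$, and
\eqref{e:mclt} applies.

Put $R=t^{1/\alpha}$ and
$$U_t(x)=t^{1/2}kF_k\sum_yp_t(y-x)Q_{k-1,t}(m_t(y)).$$
By Proposition \ref{p:red}(b), $\|t^{1/2}\tau_xJ_t-U_t(x)\|_2\to0$, uniformly
in $x$. By \eqref{e:app} and Lemma \ref{l:ker},
\begin{equation}\label{e:U}
\|U_t(x)\|_4\le C,\qquad\|U_t(x)-U_t(x')\|_4\le C|x-x'|/R .
\end{equation}
In view of \eqref{e:Gam2}, we may replace $t\Gamma_N(t)$ in \eqref{e:crit} by
$$N^{-d}\sum_x\varphi(x/N)^2\lambda_xU_t(x)^2.$$
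We modify this sum in three steps, measuring the errors in $L^1(\nu)$.

First we replace $\lambda_x$ by its average over $x+[0,\ell)^d$, with $\ell$
fixed. By a shift of the summation index, \eqref{e:U} and the smoothness of
$\varphi$, the error tends to $0$. Next we replace this average by
$\bar\lambda$. By the ergodic theorem and \eqref{e:U}, the error is uniformly
small if $\ell$ is large. Lastly we replace $U_t(x)^2$ by
$$K^{-d}\int_{[0,K]^d}U_t(x+\lfloor Rz\rfloor)^2dz,$$
with $K$ fixed. The error tends to $0$ because $R/N\to0$.

The local limit theorem, which follows from \eqref{e:ass} by Fourier
inversion, and Scheff\'e's lemma give
$R^dp_t(\lfloor R\,\cdot\rfloor-\lfloor Rz\rfloor)\to\bar p_1(\cdot-z)$ in
$L^1(\R^d)$. By Lemma \ref{l:lin}(b), the finite-dimensional distributions of
$U_t(\lfloor Rz\rfloor)$ converge to those of $U(z)$. Hence, by \eqref{e:U},
the last average is bounded in $L^2$ and converges in law to
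$K^{-d}\int_{[0,K]^d}U^2$. Its law does not depend on $x$. The Gaussian field
$X$ has a spectral density and is therefore ergodic, so this limit is close
to $EU(0)^2$ in $L^1$ if $K$ is large. This proves \eqref{e:crit}.

It remains to compute the constant. By \eqref{e:X},
$$V_t(y):=EX_t(0)X_t(y)=\bar\lambda\int_t^\infty\bar p_{2s}(y)ds
=t^{-\gamma}V_1(t^{-1/\alpha}y),$$
and $|y|^{d-\alpha}V_1(y)\to\kappa$ as $|y|\to\infty$. Since
$k\gamma=d/\alpha$,
\begin{align*}
\alpha\bar\lambda\,EU(0)^2
&=\alpha\,k!F_k^2\int k\bar\lambda\,\bar p_2(y)V_1(y)^{k-1}dy
=-\alpha\,k!F_k^2\int\frac{\partial}{\partial t}V_t(y)^k\Big|_{t=1}dy\\
&=k!F_k^2\int\operatorname{div}\big(yV_1(y)^k\big)dy
=k!F_k^2\,\kappa^k\,\frac{2\pi^{d/2}}{\Gamma(d/2)} .
\end{align*}
The last equality is the divergence theorem on large balls.
\qed

\bigskip
\noindent{\bf Proof of Corollary \ref{c:herm}}
Theorem \ref{t:main}(a) and the description of $Y_k$ in Subsection 2.2 give
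convergence of the finite-dimensional distributions. Apply \eqref{e:var} with
$\psi$ the indicator of $n$ consecutive sites and $N=n+1$. It shows that a
sum of $n$ consecutive translates of $f$ has variance at most $Cn^{2H}$.
Hence $E(\xi^N_t-\xi^N_s)^2\le C|t-s|^{2H}$, with $C$ independent of $N$.
Since $2H>1$, Kolmogorov's criterion gives tightness in $C([0,\tau])$.
\qed

\end{document}
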